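\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{restatemain}{Theorem~\ref{thm:main}}
\newtheorem*{restatepicks}{Theorem~\ref{thm:picks}}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent {\bf #1}:}

\title{A Proof of the $k$--out Conjecture for Every $k\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that if every vertex of a simple $n$ vertex graph samples $k\ge 2$ of its incident edges, then the expected number of edges that join different connected components of the sample is at most $75n/k$.

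Holm, King, Thorup, Zamir and Zwick [FOCS'19] proved a bound of $\bigO(n/k)$ for $k\ge c\log n$, where $c$ is a large constant. They conjectured that it also holds for smaller $k$, possibly for all $k\ge2$.

Our result confirms the strongest form of this conjecture. The bound is tight up to the constant, and it is false for $k=1$. The proof transfers to random sampling an idea from Nowicki's deterministic spanning forest algorithm for the Congested Clique: a vertex of large degree has a large cluster that can pay for its edges, and the payments of overlapping clusters form a geometric series. It also applies to weighted graphs and to multigraphs.
\end{abstract}

\section{Introduction and related work}

In this paper, we show that two random edges per vertex are enough to identify the connected components of any simple graph, up to $\bigO(n)$ remaining edges in expectation.

Given a graph $G$ and a spanning subgraph $G'$, an edge of $G$ is an \emph{inter-component edge} if its endpoints lie in different connected components of $G'$. These are the edges that survive the contraction of $G'$. Many graph algorithms sample a sparse $G'$, contract it, and continue on what is left, so their cost depends on the number of such edges.

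The classical bound of this kind is the sampling lemma of Karger, Klein and Tarjan \cite{KKT95}. If every edge is sampled independently with probability $p$, then at most $n/p$ inter-component edges remain in expectation. For a graph with $m$ edges, a sample of size $\bigO(n)$ may therefore still leave a constant fraction of the edges. One can do much better by sampling per vertex.

\subsection{The $k$--out sampling model}

\begin{definition}
In a \emph{random $k$--out subgraph} of a simple graph $G$, every vertex $x$ independently chooses a uniformly random set of $\min\{k,\deg(x)\}$ incident edges. The subgraph consists of the edges chosen by at least one endpoint.
\end{definition}

Such a subgraph has at most $kn$ edges, and a vertex needs to know only its own neighbours to make its choice. The model has been used in two lines of algorithmic work.

\paragraph{Connectivity}
Holm et al.\ \cite{HKTZZ19} use $k$--out sampling in communication protocols and parallel algorithms for the Spanning Forest problem. Fast shared memory implementations also begin by contracting a small constant number of edges per vertex \cite{SBB18,DHS20}.

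\paragraph{Minimum cuts}
Ghaffari, Nowicki and Thorup \cite{GNT20} show that contracting two random edges per vertex preserves a fixed nontrivial minimum cut with constant probability. It also leaves only $\bigO(n/\delta)$ vertices, where $\delta$ is the minimum degree. They reduce the number of \emph{edges} to $\bigO(n)$ in a separate step.

\subsection{Inter-component edges of $k$--out subgraphs}

The first results on $k$--out subgraphs concern dense graphs. Fenner and Frieze \cite{FF82} proved that a random $2$--out subgraph of the complete graph is connected with high probability. Frieze and Johansson \cite{FJ17} studied graphs of minimum degree above $n/2$.

The question for arbitrary graphs was raised by Holm, King, Thorup, Zamir and Zwick \cite{HKTZZ19}. They proved that a random $k$--out subgraph leaves $\bigO(n/k)$ inter-component edges in expectation if $k\ge c\log n$, and that no better bound is possible for any $k\ge2$. They conjectured that the bound holds for all $k$ larger than some constant, and possibly for every $k\ge 2$. We call this statement the \emph{$k$--out conjecture}. We are not aware of an earlier proof for any constant $k$, which is the range in which the sample has linear size.

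A related \emph{deterministic} statement is known. Jurdzi\'nski and Nowicki \cite{JN18} gave a rule by which every vertex marks at most two edges, so that a vertex of degree $\delta$ ends up in a component with more than $\delta$ vertices. Nowicki \cite{Now21} combined this rule with a sparsification technique of Korhonen \cite{Kor16} to compute spanning forests, and then minimum spanning trees, in $\bigO(1)$ rounds of the Congested Clique. His analysis lets the vertices of a component pay for its edges. The components fall into logarithmically many size classes, but the amounts charged to one component by all the classes decrease geometrically, so the total is $\bigO(n)$. This way of counting is our starting point.

\section{Our results}

Our main result is a proof of the $k$--out conjecture in the whole range $k\ge 2$.

\begin{theorem}\label{thm:main}
Let $G$ be a simple graph with $n$ vertices and let $k\ge2$. The expected number of inter-component edges of a random $k$--out subgraph of $G$ is at most $75n/k$.
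\end{theorem}

\begin{remark}
The theorem does not extend to $k=1$. A random $1$--out subgraph of the complete graph is a random mapping without fixed points. It is a standard fact that with constant probability such a mapping has two components of linear size, and then $\Omega(n^2)$ edges remain.
\end{remark}

We derive \cref{thm:main} from a stronger statement, which concerns weighted graphs and directed reachability. Let $G=(V,w)$ have symmetric weights $w_{xy}\ge0$, with $w_{xx}=0$. We write
\[
w(x,J)=\sum_{y\in J}w_{xy},\qquad d_x=w(x,V),\qquad \mu_x=\max_y w_{xy}.
\]
A \emph{pick} of a vertex $x$ with $d_x>0$ is a random arc $x\to y$, where $y$ is chosen with probability $w_{xy}/d_x$. All picks are independent, and two picks with the same endpoints are different arcs. Every vertex reaches itself.

\begin{theorem}\label{thm:picks}
Let $G=(V,w)$ have no isolated vertices, and fix a linear order on $V$. Let every vertex make $k\ge2$ picks, and let $T(x)$ be the largest vertex reachable from $x$ along the picks. Then
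\[
\E\sum_{\{x,y\}\,:\,T(x)\ne T(y)}w_{xy}\ \le\ \frac{75}{k}\sum_{x\in V}\mu_x .
\]
\end{theorem}

Vertices with the same value of $T$ lie in one connected component of the sample. Hence the theorem bounds the total weight of the inter-component edges. For a multigraph with edge multiplicities at most $\mu$, the bound is $75\mu n/k$.

The key step is a counterpart of the lemma of Jurdzi\'nski and Nowicki for random choices. It says that a vertex of degree $\delta$ is reached by $\Omega(\delta)$ vertices in expectation. This remains true if a vertex is discounted by a constant factor for every arc that it cannot avoid on the way. Our clusters are nested, and the discount turns the payments of a vertex into a geometric series.

\begin{remark}
From \cite{JN18,Now21} we take the plan of the proof; we do not use their lemmas as black boxes, and our series is indexed by the depth of nesting instead of by size. Two further ingredients are also borrowed. Exchanging a real pick with an imaginary one is a form of backwards analysis, which Chan \cite{Chan98} applied to the lemma of \cite{KKT95}. Bounding the expected number of pivotal arcs from below and integrating is a standard method in percolation theory, see e.g.\ \cite{DT16}.
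\end{remark}

The case $k=2$ has two immediate consequences. The first one shows that a $2$--out contraction reduces the number of edges by itself.

\begin{corollary}\label{cor:cut}
Let $G$ be a connected simple graph, and fix a minimum cut with at least two vertices on each side. Let every vertex make two picks, contract the picked edges, and discard the loops. With probability at least $1/256$ no edge of the cut is picked. Conditioned on this event, the expected number of remaining edges is at most $39n$.
\end{corollary}

The second one matches the known round complexity \cite{JN18,Now21} with an algorithm that needs neither sketches nor a separate sparsification procedure.

\begin{corollary}\label{cor:clique}
In the Congested Clique, gathering a random $2$--out subgraph and then its inter-component edges yields a spanning forest in $\bigO(1)$ expected rounds.
\end{corollary}

\subsection{Structure of the rest of the paper}
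\Cref{sec:cluster} proves the lower bound on the size of a cluster. In \cref{sec:picks} we charge the edges to clusters and obtain \cref{thm:picks}. \Cref{sec:kout} derives \cref{thm:main} and the two corollaries.

\section{Degrees and clusters under random picks}\label{sec:cluster}

In this section we bound from below the discounted size of the set of vertices that reach a fixed vertex. Given a digraph and vertices $x\neq v$ such that $x$ reaches $v$, we call an arc \emph{unavoidable} if it lies on every path from $x$ to $v$. We denote the number of such arcs by $b(x,v)$. If $x$ does not reach $v$, we set $b(x,v)=\infty$ and $(5/6)^\infty=0$.

\begin{lemma}\label{lem:cluster}
Let $v$ be a vertex of a weighted graph in which $d_x>0$ for all $x\ne v$. If every vertex other than $v$ makes $k\ge2$ picks, then
\[
\E\sum_{x\ne v}\mu_x\Big(\frac56\Big)^{b(x,v)}\ \ge\ \frac{2}{25}\,d_v .
\]
\end{lemma}

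The rest of this section is devoted to the proof of \cref{lem:cluster}. In \cref{subsec:thin} we replace the discount by a random deletion of picks. In \cref{subsec:diff} we prove a differential inequality for the resulting digraph, and in \cref{subsec:int} we integrate it.

\subsection{Thinned picks}\label{subsec:thin}

Fix $\rho\in[2/3,1)$. Let every vertex $x\ne v$ make two picks, and \emph{retain} each pick independently with probability $\rho$. Let $H_\rho$ be the digraph of retained picks, and let $b_\rho(x)$ be the value of $b(x,v)$ in $H_\rho$. Let $I$ be the set of vertices that reach $v$ in $H_\rho$; in particular $v\in I$. We are interested in the two quantities
\[
M(\rho)=\E\sum_{x\in I\setminus\{v\}}\mu_x,\qquad
B(\rho)=\E\sum_{x\in I\setminus\{v\}}\mu_x\,b_\rho(x).
\]

For $x\ne v$, let $I_x$ be the set of vertices that reach $v$ in $H_\rho-x$. We repeatedly use three observations:
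\begin{itemize}
\item the set $I_x$ does not depend on the picks of $x$;
\item $x\in I$ if and only if some retained pick of $x$ lands in $I_x$;
\item if $x\notin I$, then $I=I_x$.
\end{itemize}
A vertex $y\ne v$ is \emph{fragile} if exactly one of its retained picks lands in $I_y$.

Put $\alpha(x,J)=w(x,J)/d_x$, and for $\alpha\in[0,1]$ define
\[
p(\alpha)=(1-\rho\alpha)^2,\qquad s(\alpha)=\frac{2\rho\alpha}{1-\rho\alpha},\qquad g(\alpha)=\max\{0,\,1-2\alpha\}.
\]
Condition on all picks other than those of $y$, and let $\alpha=\alpha(y,I_y)$. Then
\begin{equation}\label{eq:prob}
\Pr[y\notin I]=p(\alpha),\qquad \Pr[y\text{ is fragile}]=2\rho\alpha(1-\rho\alpha)=s(\alpha)\,p(\alpha).
\end{equation}

The function $g$ will be the value of an edge that leaves $I$. It ignores edges into vertices that already have half of their weight in $I$, since such vertices have too few other neighbours to make $I$ grow. We need two elementary inequalities.

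\begin{fact}\label{fact:calc}
For $0\le\alpha\le\beta\le1$ we have
\begin{enumerate}
\item[(a)] $(1-\alpha)\,s(\alpha)\,g(\alpha)\ge\alpha\, g(\alpha)$,
\item[(b)] $p(\alpha)g(\alpha)-p(\beta)g(\beta)\le\frac52\big(p(\alpha)-p(\beta)\big)$.
\end{enumerate}
\end{fact}
\begin{proof}
In (a) both sides vanish for $\alpha\ge1/2$. For $\alpha\le1/2$ it suffices that $2\rho(1-\alpha)\ge1-\rho\alpha$. This is the same as $\rho(2-\alpha)\ge1$, which holds because $\rho\ge2/3$.

Part (b) says that $p\cdot(\frac52-g)$ is nonincreasing. On $[1/2,1]$ this function equals $\frac52p$. On $[0,1/2]$ it equals $(1-\rho\alpha)^2(\frac32+2\alpha)$, and its derivative is $(1-\rho\alpha)(2-3\rho-6\rho\alpha)\le0$.
\end{proof}

\subsection{A differential inequality}\label{subsec:diff}

\begin{lemma}\label{lem:diff}
For every $\rho\in[2/3,1)$ we have $d_v\le\frac52\big(M(\rho)+B(\rho)\big)$.
\end{lemma}

To prove the lemma we compare four expectations:
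\begin{align*}
Z&=\E\sum_{y\in I}\ \sum_{x\notin I}w_{xy}\,g\big(\alpha(x,I)\big),&
S&=\E\sum_{x\notin I}w_{xv}\,g\big(\alpha(x,I)\big),\\
F&=\E\sum_{y\text{ fragile}}\ \sum_{x\notin I}w_{xy}\,g\big(\alpha(x,I)\big),&
F_0&=\E\sum_{y\text{ fragile}}\ \sum_{x\notin I_y\cup\{y\}}w_{xy}\,g\big(\alpha(x,I_y)\big).
\end{align*}
Here $Z$ is the value of all edges that leave $I$. The parts contributed by $v$ and by the fragile vertices are $S$ and $F$. Fragile vertices belong to $I\setminus\{v\}$, so
\begin{equation}\label{eq:Z}
S+F\le Z.
\end{equation}
The quantity $F_0$ is similar to $F$, but it evaluates the edges of a fragile vertex $y$ as if $y$ had not joined $I$ yet. We first show that these edges alone are worth as much as the whole boundary.

\begin{fact}\label{fact:grow}
$F_0\ge Z$.
\end{fact}
\begin{proof}
The inner sum in $F_0$ does not depend on the picks of $y$. By \eqref{eq:prob}, we may replace the indicator of the event that $y$ is fragile by $s(\alpha(y,I_y))$ times the indicator of $y\notin I$. On the latter event $I_y=I$. Writing $\alpha_x=\alpha(x,I)$, we get
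\[
F_0=\E\sum_{y\notin I}\ \sum_{x\notin I}w_{xy}\,s(\alpha_y)\,g(\alpha_x).
\]
The function $s$ is increasing and $g$ is nonincreasing. Thus for all $x,y$,
\[
s(\alpha_y)g(\alpha_x)+s(\alpha_x)g(\alpha_y)\ \ge\ s(\alpha_y)g(\alpha_y)+s(\alpha_x)g(\alpha_x).
\]
The weights are symmetric, and $\sum_{x\notin I}w_{xy}=(1-\alpha_y)d_y$. Together with \cref{fact:calc}(a), this gives
\[
F_0\ \ge\ \E\sum_{y\notin I}d_y(1-\alpha_y)\,s(\alpha_y)\,g(\alpha_y)\ \ge\ \E\sum_{y\notin I}d_y\,\alpha_y\,g(\alpha_y)=Z. \qedhere
\]
\end{proof}

Next, we show that the value lost between $F_0$ and $F$ is accounted for by unavoidable arcs.

\begin{fact}\label{fact:loss}
$F_0-F\le\frac52B(\rho)$.
\end{fact}
\begin{proof}
Fix distinct vertices $x,y\ne v$, and let $D_{xy}$ be the event that $y$ is fragile, $x\notin I_y$ and $x\in I$. We claim that the ordered pair $(x,y)$ contributes at most $\frac52w_{xy}\Pr[D_{xy}]$ to $F_0-F$.

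Condition on all picks other than those of $x$. This determines $I_x$, and also the set $J\subseteq I_x$ of vertices that reach $v$ in $H_\rho-\{x,y\}$. We have $x\notin I_y$ exactly when no retained pick of $x$ lands in $J$, and in that case $I_y=J$. Note also that $x\notin I$ implies $x\notin I_y$. Hence, unless $y$ has exactly one retained pick in $J$, the pair contributes nothing to $F_0$ or $F$.

Suppose that $y$ has exactly one retained pick in $J$. Let $\alpha=\alpha(x,J)$ and $\beta=\alpha(x,I_x)\ge\alpha$.
\begin{itemize}
\item With probability $p(\alpha)$ we have $x\notin I_y$. Then $y$ is fragile, and the pair contributes $w_{xy}g(\alpha)$ to $F_0$.
\item With probability $p(\beta)$ we even have $x\notin I$. Then $I=I_x$, and the pair contributes $w_{xy}g(\beta)$ to $F$.
\end{itemize}
The conditional probability of $D_{xy}$ is $p(\alpha)-p(\beta)$, so the claim follows from \cref{fact:calc}(b).

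When $D_{xy}$ occurs, every path from $x$ to $v$ passes through $y$. A simple path must leave $y$ along its only retained pick into $I_y$, so this arc is unavoidable. Different vertices $y$ give different arcs. Therefore, for a fixed $x\in I$, at most $b_\rho(x)$ of the events $D_{xy}$ occur, and for $x\notin I$ none of them occurs. Summing the claim over all pairs and using $w_{xy}\le\mu_x$ completes the proof.
\end{proof}

\begin{fact}\label{fact:source}
$S\ge d_v-\frac52M(\rho)$.
\end{fact}
\begin{proof}
Fix $x\ne v$, condition on all picks other than those of $x$, and let $\beta=\alpha(x,I_x)$. The contribution of $x$ to $S$ is $w_{xv}p(\beta)g(\beta)$. By \cref{fact:calc}(b) with $\alpha=0$, it is at least $w_{xv}\big(1-\frac52(1-p(\beta))\big)$. Since $1-p(\beta)$ is the conditional probability of $x\in I$, we obtain
\[
S\ge\sum_{x\neq v}w_{xv}\Big(1-\tfrac52\Pr[x\in I]\Big)\ge d_v-\tfrac52M(\rho).\qedhere
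\]
\end{proof}

\begin{proof}[Proof of \cref{lem:diff}]
Combining \eqref{eq:Z} with the three facts above,
\[
d_v-\tfrac52M(\rho)\ \le\ S\ \le\ Z-F\ \le\ F_0-F\ \le\ \tfrac52B(\rho).\qedhere
\]
\end{proof}

\subsection{Obtaining the discounted bound}\label{subsec:int}

\paragraph{Integration}
We use the Margulis--Russo formula \cite{Rus81} in the following form. Let finitely many items be retained independently with probability $\rho$, and let $A$ be an event that is preserved by retaining more items. Then $\rho\,\frac{d}{d\rho}\Pr[A]$ is the expectation of the following count: if $A$ occurs, the number of retained items whose individual removal destroys $A$, and otherwise zero.

Fix the endpoints of all picks and apply the formula to the event $x\in I$. The items counted are exactly the unavoidable arcs. Averaging over the endpoints, and summing over $x$ with coefficients $\mu_x$, gives $\rho M'(\rho)=B(\rho)$. Thus \cref{lem:diff} states that
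\[
d_v\le\tfrac52\,\big(\rho M(\rho)\big)'.
\]
Integration over $[2/3,5/6]$ yields $d_v/6\le\frac52\cdot\frac56\,M(5/6)$, that is, $M(5/6)\ge\frac2{25}d_v$.

\paragraph{The final step}
Let $H$ be the digraph from \cref{lem:cluster}, with $k$ picks per vertex. We can generate $H_{5/6}$ from $H$ by taking the first two picks of each vertex and retaining each of them with probability $5/6$. A vertex $x$ reaches $v$ in $H_{5/6}$ only if it reaches $v$ in $H$ and all the $b(x,v)$ unavoidable arcs of $H$ are retained. Given $H$, this has probability at most $(5/6)^{b(x,v)}$. Hence
\[
\E\sum_{x\ne v}\mu_x(5/6)^{b(x,v)}\ge M(5/6)\ge\tfrac2{25}d_v,
\]
and \cref{lem:cluster} follows.

\section{The bound for weighted picks}\label{sec:picks}

In this section we charge the edges between different values of $T$ to the clusters given by \cref{lem:cluster}.

\begin{restatepicks}
Let $G=(V,w)$ have no isolated vertices, and fix a linear order on $V$. Let every vertex make $k\ge2$ picks, and let $T(x)$ be the largest vertex reachable from $x$ along the picks. Then
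\[
\E\sum_{\{x,y\}\,:\,T(x)\ne T(y)}w_{xy}\ \le\ \frac{75}{k}\sum_{x\in V}\mu_x .
\]
\end{restatepicks}

For intuition, consider a simple graph in which all degrees are $\Theta(\delta)$. Two picks per vertex leave $\bigO(n/\delta)$ components \cite{GNT20}. The other picks sample each edge with probability about $(k-2)/\delta$, so the lemma of \cite{KKT95} suggests that $\bigO(n/(k-2))$ edges remain. This reasoning needs a third pick, and repeating it for every degree class would cost a logarithmic factor.

Our proof does not split the picks or the degrees into groups. In \cref{subsec:critical} we express the expected weight of the edges through vertices that depend on a single pick. In \cref{subsec:charge} we show that each such vertex has a cluster, and that the clusters together charge every vertex a bounded amount.

Throughout, $H$ is the digraph of all picks, $b(\cdot,\cdot)$ refers to $H$, and $X$ is the sum inside the expectation in \cref{thm:picks}.

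\subsection{A reduction to critical vertices}\label{subsec:critical}

For distinct vertices $u,y$, let $t_u(y)$ be the largest vertex reachable from $y$ in $H-u$. The function $t_u$ does not depend on the picks of $u$. If these picks land in $y_1,\dots,y_k$, then
\begin{equation}\label{eq:T}
T(u)=\max\{u,\,t_u(y_1),\dots,t_u(y_k)\},
\end{equation}
because a simple path from $u$ starts with one of the picks and never returns to $u$. Moreover,
\begin{equation}\label{eq:iff}
T(y)>T(u)\quad\Longleftrightarrow\quad t_u(y)>T(u),
\end{equation}
because a path that ends in a vertex larger than $T(u)$ cannot visit $u$.

\begin{definition}
A vertex $u$ is \emph{critical} if there is an index $i$ such that $t_u(y_i)>u$ and $t_u(y_i)>t_u(y_j)$ for all $j\ne i$. In that case we denote the $i$-th pick of $u$ by $e_u$, and we put
\[
L_u=\{x\ne u:\ t_u(x)<T(u)\},\qquad a_u=w(u,L_u).
\]
If $u$ is not critical, we put $L_u=\emptyset$ and $a_u=0$.
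\end{definition}

\begin{lemma}\label{lem:swap}
$k\,\E X=\E\sum_{u\in V}a_u$.
\end{lemma}
\begin{proof}
Fix $u$, and let $y_0$ be the endpoint of one more independent pick of $u$, which we do not add to $H$. For $i\in\{0,\dots,k\}$, let $A_i$ be the event that $t_u(y_i)>u$ and $t_u(y_i)>t_u(y_j)$ for all $j\in\{0,\dots,k\}\setminus\{i\}$. Given the picks of the other vertices, $y_0,\dots,y_k$ are independent and identically distributed. Hence all the events $A_i$ have the same probability.

By \eqref{eq:T} and \eqref{eq:iff}, $A_0$ is the event $T(y_0)>T(u)$. Therefore
\[
d_u\Pr[A_0]=\E\sum_{y\,:\,T(y)>T(u)}w_{uy}.
\]
The events $A_1,\dots,A_k$ are disjoint, and their union is the event that $u$ is critical and $y_0\in L_u$. It follows that $k\,d_u\Pr[A_0]=\E\, a_u$. We sum this identity over $u$. Every pair counted in $X$ appears exactly once, at its endpoint with the smaller value of $T$.
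\end{proof}

\subsection{Charging the critical vertices to their clusters}\label{subsec:charge}

The cluster of a critical vertex $u$ consists of the vertices of $L_u$ that reach $u$. We let a vertex $x\in L_u$ pay $\mu_x(5/6)^{b(x,u)}$ to $u$; this amount is zero if $x$ is outside the cluster. \Cref{fact:receive} bounds what a critical vertex receives, and \cref{fact:pay} bounds what a vertex pays.

\begin{fact}\label{fact:receive}
For every vertex $u$ we have $\displaystyle\ \E\, a_u\le\frac{25}{2}\,\E\sum_{x\in L_u}\mu_x\Big(\frac56\Big)^{b(x,u)}$.
\end{fact}
\begin{proof}
Fix a vertex $\theta>u$ and a set $L\subseteq V\setminus\{u\}$ of vertices smaller than $\theta$. Let $\mathcal{E}$ be the event that $u$ is critical, $T(u)=\theta$ and $L_u=L$. As $\theta$ and $L$ vary, these events partition the event that $u$ is critical. It is therefore enough to prove the inequality conditioned on $\mathcal{E}$, assuming that $\mathcal{E}$ has positive probability.

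Let $R=V\setminus(L\cup\{u\})$. For $y\in R$, let $t'(y)$ be the largest vertex reachable from $y$ in $H[R]$. We claim that $\mathcal{E}=\mathcal{E}_1\cap\mathcal{E}_2$, where:
\begin{itemize}
\item $\mathcal{E}_1$ says that all picks of the vertices of $L$ land in $L\cup\{u\}$;
\item $\mathcal{E}_2$ says that $t'(y)\ge\theta$ for all $y\in R$, that exactly one pick of $u$ lands in $R$, and that its endpoint $y$ has $t'(y)=\theta$.
\end{itemize}
Indeed, $\mathcal{E}$ implies $\mathcal{E}_1$, since a pick from $x\in L$ to $y\in R$ would give $t_u(x)\ge t_u(y)\ge\theta$. Now assume $\mathcal{E}_1$. A path in $H-u$ that enters $L$ stays in $L$, where all vertices are smaller than $\theta$. So $t_u(x)<\theta$ for every $x\in L$. For $y\in R$, we have $t_u(y)\ge\theta$ if and only if $t'(y)\ge\theta$, and then the two values are equal. Thus, under $\mathcal{E}_1$, the events $\mathcal{E}$ and $\mathcal{E}_2$ coincide.

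The event $\mathcal{E}_2$ does not depend on the picks of the vertices of $L$, and $\mathcal{E}_1$ restricts each of those picks separately. Conditioned on $\mathcal{E}$, they are therefore independent picks in the induced graph $G[L\cup\{u\}]$. In this graph:
\begin{itemize}
\item every vertex of $L$ has positive degree, because $\Pr[\mathcal{E}_1]>0$;
\item the degree of $u$ is $w(u,L)=a_u$;
\item the largest weight at a vertex $x$ is at most $\mu_x$.
\end{itemize}
Every simple path of $H$ from $x\in L$ to $u$ uses only picks of the vertices of $L$, so these picks determine $b(x,u)$. The required inequality is now \cref{lem:cluster}, applied to $G[L\cup\{u\}]$ with $v=u$.
\end{proof}

\begin{fact}\label{fact:pay}
For every outcome of the picks and every vertex $x$ we have $\displaystyle\sum_{u\,:\,x\in L_u}\Big(\frac56\Big)^{b(x,u)}\le6$.
\end{fact}
\begin{proof}
Consider a critical vertex $u$ such that $x\in L_u$ and $x$ reaches $u$. In $H-u$, the vertex $x$ reaches only vertices smaller than $T(u)$. Hence $T(x)=T(u)$, and every path from $x$ to $T(x)$ visits $u$. A simple path must leave $u$ along a pick whose endpoint $y$ has $t_u(y)\ge T(u)$, and $e_u$ is the only such pick. Thus $e_u$ lies on every path from $x$ to $T(x)$.

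Fix a simple path $P$ from $x$ to $T(x)$. All the vertices $u$ considered above lie on $P$; let $u_1,\dots,u_r$ be their order along $P$. For $i<j$, the arc $e_{u_i}$ lies on every path from $x$ to $u_j$. Otherwise, we could extend a path that avoids it by the part of $P$ after $u_j$, and reach $T(x)$ without using $e_{u_i}$. Consequently $b(x,u_j)\ge j-1$, and the sum is at most $\sum_{j\ge1}(5/6)^{j-1}=6$.
\end{proof}

\paragraph{The final step}
We apply \cref{lem:swap} and \cref{fact:receive}, group the terms by the paying vertex, and use \cref{fact:pay}:
\[
k\,\E X=\sum_{u\in V}\E\, a_u\ \le\ \frac{25}{2}\,\E\sum_{x\in V}\mu_x\sum_{u\,:\,x\in L_u}\Big(\frac56\Big)^{b(x,u)}\ \le\ 75\sum_{x\in V}\mu_x .
\]
This proves \cref{thm:picks}.

\section{The $k$--out conjecture and its consequences}\label{sec:kout}

In this section we pass from independent picks to $k$--out subgraphs, and then prove the two corollaries.

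\begin{restatemain}
Let $G$ be a simple graph with $n$ vertices and let $k\ge2$. The expected number of inter-component edges of a random $k$--out subgraph of $G$ is at most $75n/k$.
\end{restatemain}
\begin{proof}
Discard the isolated vertices and give every edge weight $1$, so that $\mu_x=1$ for all $x$. Let every vertex $x$ make $k$ picks. Then let it add uniformly random further incident edges, until it has $\min\{k,\deg(x)\}$ distinct ones. By symmetry the resulting set is uniformly distributed, and the sets of different vertices are independent. We have thus generated a random $k$--out subgraph that contains all the picks.

If $T(x)=T(y)$, then $x$ and $y$ are connected in this subgraph. So every inter-component edge is counted in \cref{thm:picks}, and the bound follows.
\end{proof}

\subsection{Applications of two picks per vertex}

\paragraph{Minimum cuts}
We prove \cref{cor:cut}. The bound on the probability is the argument of \cite{GNT20}, which we repeat for completeness. Let $\lambda$ be the size of the cut, and let $c_x$ be the number of its edges incident to $x$. We have $c_x\le\deg(x)/2$, as otherwise moving $x$ to the other side would give a smaller cut. All degrees are at least $\lambda$, so $\sum_xc_x/\deg(x)\le2$. Since $1-z\ge4^{-z}$ for $z\in[0,1/2]$, the picks avoid the cut with probability
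\[
\prod_x\Big(1-\frac{c_x}{\deg(x)}\Big)^2\ge4^{-4}=\frac1{256}.
\]
Conditioned on this event, they are independent picks in the graph obtained by deleting the edges of the cut. That graph has no isolated vertices. By \cref{thm:picks}, at most $75n/2$ of its edges survive the contraction in expectation. Adding the $\lambda<n$ edges of the cut gives at most $39n$.

\paragraph{Congested Clique implementation}
In the Congested Clique, each of $n$ players knows the edges of one vertex, and every pair of players can exchange $\bigO(\log n)$ bits per round. The procedure from \cref{cor:clique} is given as \cref{alg:sf}.

\begin{algorithm}[H]
every vertex sends its edges of a random $2$--out subgraph to a coordinator\\
the coordinator sends to every vertex the label of its component in this subgraph\\
neighbours exchange their labels\\
every edge whose endpoints have different labels is sent to the coordinator\\
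the coordinator outputs a spanning forest of all the edges it has received
\caption{SPANNING FOREST BY $2$--OUT SAMPLING}\label{alg:sf}
\end{algorithm}

The endpoints of every edge of $G$ are connected by received edges, so the output is always correct. The first three lines take $\bigO(1)$ rounds. In the fourth line, let $Y$ be the number of inter-component edges, and make the endpoint with the smaller identifier responsible for each of them. The coordinator collects the number of edges held by every player and splits the edges into $\lceil Y/n\rceil$ batches of size at most $n$.

Lenzen's routing protocol \cite{Len13} delivers in $\bigO(1)$ rounds any set of messages in which every player sends and receives at most $n$ messages. The algorithm therefore takes $\bigO(1+Y/n)$ rounds. By \cref{thm:main} we have $\E Y\le75n/2$, which proves \cref{cor:clique}.

\end{document}
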